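# The spectral large sieve for GL(n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the norm of the spectral large sieve for cusp forms on $SL_n(\mathbb Z)$, up to a factor $(TN)^{o(1)}$, for every $n$ and every length $N$. For Maass forms with spectral parameter at most $T$ it is
$$T^{d_n}+\sum_{k=2}^nT^{d_n-d_k}N^{k/n},\qquad d_k=\dim SL_k(\mathbb R)/SO(k).$$
For $n=3$ this is $T^5+T^3N^{2/3}+N$. In particular, the bound "size of the family plus length" is false for cusp forms for every $n\ge3$. We prove the corresponding result for spectral windows of every size. As an application we prove Sarnak's density hypothesis at the archimedean place in the spectral aspect.

## 1. Introduction

Fix $n\ge2$. Throughout, $\pi$ is a cuspidal automorphic representation of $PGL_n$ over $\mathbb Q$ that is unramified at all finite places. Its infinitesimal character $\mu_\pi\in\mathbb C^n/S_n$ is normalized so that the principal series induced from $|\cdot|^{\mu_1},\dots,|\cdot|^{\mu_n}$ has infinitesimal character $\mu$. We call $\pi$ a *Maass form* if $\pi_\infty$ has an $SO(n)$-fixed vector. Let $\mathcal M(T)$ be the set of Maass forms with $\|\mu_\pi\|\le T$. By the Weyl law [Mü], for large $T$,
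$$\#\mathcal M(T)\asymp T^{d_n},\qquad d_k=\tfrac12(k-1)(k+2).$$

Let $\lambda_\pi(m)$, $m\in\mathbb N^{n-1}$, be the Hecke-normalized Fourier coefficients. They are indexed so that $\lambda_\pi(m_1,1,\dots,1)$ is the $m_1$-th coefficient of $L(s,\pi)$. Put
$$|m|=m_1m_2^2\cdots m_{n-1}^{n-1},\qquad w_\pi=L(1,\pi,\mathrm{Ad})^{-1},\qquad w(\mathcal G)=\sum_{\pi\in\mathcal G}w_\pi .$$
The large sieve norm of a finite family $\mathcal G$ is
$$\Delta(\mathcal G,N)=\sup_{\|a\|_2=1}\ \sum_{\pi\in\mathcal G}w_\pi\Big|\sum_{|m|\le N}a_m\lambda_\pi(m)\Big|^2 .$$
Let $\Delta_1\le\Delta$ be the same supremum over sequences supported on $m=(m_1,1,\dots,1)$. Both norms are at least $w(\mathcal G)$ for $N\geq 1$.

### Previous results

We omit factors $(TN)^\varepsilon$ in this summary.

For $n=2$, Deshouillers and Iwaniec [DI] proved the optimal bound $T^2+N$. Jutila [Ju] proved $HT+N$ for windows of length $H$.

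For $n=3$, Blomer and Buttcane [BB] used the Kuznetsov formula to prove $\Delta_1\ll T^5+T^2N$ away from the Weyl chamber walls. Their method gives $T^3+T^2N$ in unit windows. They also showed that the Eisenstein series in that formula contribute $T^2N$ to the first bound. Buttcane [Bu, Problem 2] therefore posed the problem of removing this contribution, in order to improve the large sieve. Young [Yo] then proved $\Delta_1\ll T^5+T^2N^{2/3}+N$ for cusp forms in unit windows. He asked for an extension to larger windows, and whether $T^2N$ can be replaced by $TN$ in unit windows.

For $n\ge4$, trace formulae give orthogonality for short sums; see [MT] and [AJ]. For very long sums, the theorem of Pascadi and Thorner [PT] gives the bound $N+T^{d_n+n^2/2}$ for the unweighted form of $\Delta_1(\mathcal M(T),N)$. To my knowledge, the true order was not known for any $n\ge3$.

### New results

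**Theorem 1.** For large $T$ and all $N\ge1$,
$$\Delta(\mathcal M(T),N)=\Big(T^{d_n}+\sum_{k=2}^nT^{d_n-d_k}N^{k/n}\Big)(TN)^{o(1)} .$$
In the upper bound, $(TN)^{o(1)}$ can be replaced by a constant depending only on $n$. The same formula holds for $\Delta_1$ if $n\le3$ or $N\le T^{3n}$.

Thus the bound $\Delta\ll T^{d_n}+N$ holds for $N\le T^n$ and for $N\ge T^{n^2}$. When $n\ge3$ it fails by a power of $T$ for $N=T^a$ with $n<a<n^2$. For $n=3$ we get
$$\Delta_1(\mathcal M(T),N)=(T^5+T^3N^{2/3}+N)(TN)^{o(1)}.$$
This says exactly what is gained by removing the Eisenstein series, and so answers the large sieve question behind Buttcane's problem. The proof does not use the Kuznetsov formula.

Theorem 1 is a case of a result for arbitrary windows, with no assumption of sphericity, temperedness or distance from the walls. Let $1\le H\le T$, and let $\nu\in i\mathbb R^n$ satisfy $\|\nu\|\le T$. Let $\mathcal F(\nu,H)$ be the set of $\pi$ with $\|\mu_\pi-\nu\|\le H$ for some ordering of $\mu_\pi$. Put
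$$V=H^{n-1}T^{n(n-1)/2},$$
$$B(N)=1+\min\Big\{\frac N{HT^{n-1}},\ \sum_{k=2}^n\frac{N^{k/n}}{H^{k-1}T^{k(k-1)/2}}\Big\},\qquad B_1(N)=1+\min\Big\{\frac N{HT^{n-1}},\ \frac{N^{2/n}}{HT}\Big\}.$$
Note that $B\asymp B_1$ for $N\ll(HT^2)^n$.

**Theorem 2.** Let $\mathcal G\subset\mathcal F(\nu,H)$ and $N\ge1$.

(a) We have $\Delta(\mathcal G,N)\ll_n VB(N)$.

(b) If $w(\mathcal G)\ge1$, then
$$\Delta(\mathcal G,N)\gg_{n,\varepsilon}(TN)^{-\varepsilon}w(\mathcal G)B(N),\qquad \Delta_1(\mathcal G,N)\gg_{n,\varepsilon}(TN)^{-\varepsilon}w(\mathcal G)B_1(N).$$

(c) If $\#\mathcal G\gg V$ and $T$ is large, then $\Delta(\mathcal G,N)=VB(N)(TN)^{o(1)}$. The same holds for $\Delta_1$ if $n\le3$ or $N\le(HT^2)^n$. Both statements remain true without the weights $w_\pi$.

Theorem 1 follows by taking $\nu=0$ and $H=T$. By the Weyl law and the pigeonhole principle, families as in (c) exist for every $n\le H\le T$. For $n=3$ and bounded $H$, the true order is $T^3+\min(TN,\ T^2N^{2/3}+N)$. This answers both of Young's questions for cusp forms. For $n\geq4$ and $N>(HT^2)^n$, we prove the matching lower bound only for $\Delta$, not for $\Delta_1$.

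For a Maass form put $\sigma_\pi=\max_j|\Re\mu_{\pi,j}|$. The Ramanujan–Selberg conjecture says that $\sigma_\pi=0$.

**Theorem 3.** For fixed $0<\sigma<\frac12$,
$$\#\{\pi\in\mathcal M(T):\sigma_\pi\ge\sigma\}\ll_{n,\sigma,\varepsilon}T^{d_n-2-2(n-2)\sigma+\varepsilon}.$$

Sarnak's density hypothesis asks for the larger exponent $d_n-(n+2)\sigma$. Assing and Jana [AJ] proved the hypothesis at the finite places. At the archimedean place, the case $n=3$ is due to Blomer [Bl].

### Method

We dualize and use Rankin–Selberg theory, as in [DK] and [Yo], but work with the integral instead of the $L$-function. This bounds the large sieve norm by the integral of a squared cusp form against a count of primitive lattice vectors in a thin cone. Cusp forms of frequency $T$ concentrate on lattices whose consecutive successive minima have ratios $O(T)$. The $k$-th term of $B(N)$ comes from rank $k$ sublattices of such lattices.

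The test vectors are microlocalized in the sense of Nelson and Venkatesh [NV]. Their construction in the Kirillov model follows ideas of Jacquet–Shalika [JS] and Nelson [Ne]; we prove the estimates we need. The lower bound for $\Delta_1$ comes from a resonance similar to the one found by Iwaniec and Li [IL].

Implied constants may depend on $n$ and $\varepsilon$. We write $D_0=T^{n(n-1)/2}$.

## 2. Unfolding and lattice points

Let $G=GL_n(\mathbb R)$, with centre $Z$ and Lie algebra $\mathfrak g$. Let $\Gamma=GL_n(\mathbb Z)$ and $\mathcal X=Z\Gamma\backslash G$. Let $U$ be the upper unipotent group, with character $\psi(u)=e(\sum u_{i,i+1})$. Let $P$ be the stabilizer of the row vector $e_n$. A *monomial of degree $r$* is a product of $r$ matrix units $E_{ij}$ in the enveloping algebra. Put
$$\mathcal L_g=|\det g|^{-1/n}\mathbb Z^ng,\qquad x(g)=|\det g|^{-1/n}e_ng,\qquad D(g)=\|x(g)\|^{-n}.$$

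A smooth vector $v\in\pi_\infty$ gives a cusp form $\varphi_v$ on $\mathcal X$, with Whittaker function $W_v$. We use the following standard facts.

**(F1)** [Go] Let $\tilde m=\mathrm{diag}(m_1\cdots m_{n-1},\ m_2\cdots m_{n-1},\dots,m_{n-1},1)$, so that $\det\tilde m=|m|$. Let $\delta(a)=\prod_{i<j}|a_i/a_j|$. Then
$$\int_{U(\mathbb Z)\backslash U}\varphi_v(ug)\,\overline{\psi(\tilde mu\tilde m^{-1})}\,du=\delta(\tilde m)^{-1/2}\lambda_\pi(m)W_v(\tilde mg).$$

**(F2)** [JS], [Ba] The inner product $\langle v,v'\rangle=\int_{U\backslash P}W_v\overline{W_{v'}}\,dp$ is $G$-invariant. Moreover $\|\varphi_v\|^2=c_nw_\pi^{-1}\|v\|^2$, where $c_n$ depends only on $n$.

**(F3)** [JS, §3], [Ja, Prop. 5] Every smooth $(U,\psi)$-equivariant function on $P$ with compact support modulo $U$ equals $W_v|_P$ for some smooth $v$.

**(F4)** In the coordinates $g=pk$, with $k\in O(n)$, the invariant measure on $ZU\backslash G$ is a constant multiple of $|\det p|^{-1}dp\,dk$.

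For a Borel set $\Omega=-\Omega\subset\mathbb R^n$, let $\mathcal N_\Omega(g)$ be the number of pairs $\pm x$ of primitive vectors of $\mathcal L_g$ in $\Omega$. In this section $\varphi=\sum_\pi\varphi_{v_\pi}$ is a finite sum.

**Lemma 4.** We have
$$\int_{\mathcal X}|\varphi|^2\mathcal N_\Omega=\sum_m\int_{ZU\backslash G}\Big|\sum_\pi\lambda_\pi(m)W_{v_\pi}(g)\Big|^2\,1_\Omega\big(|m|^{1/n}x(g)\big)\,dg.$$

*Proof.* Primitive vectors up to sign correspond to $\pm P(\mathbb Z)\backslash\Gamma$. So the left side equals $\int_{ZP(\mathbb Z)\backslash G}|\varphi(g)|^21_\Omega(x(g))\,dg$, and the weight is left $U$-invariant.

Apply Parseval's identity along the last column of $U$. The zero frequency vanishes by cuspidality. The $GL_{n-1}(\mathbb Z)$-orbits of the other frequencies are represented by $(0,\dots,0,m_{n-1})$, whose stabilizer is the mirabolic subgroup of $GL_{n-1}(\mathbb Z)$. Repeating this for the other columns gives
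$$\sum_m\int_{ZU\backslash G}|\varphi_m(g)|^21_\Omega(x(g))\,dg,$$
where $\varphi_m$ is the Fourier coefficient in (F1). Substitute $g\mapsto\tilde m^{-1}g$. The Jacobian cancels the factor $\delta(\tilde m)^{-1}$. ∎

Let $r_1\le\dots\le r_n$ be the successive minima of $\mathcal L_g$, and put $y(g)=\max_jr_{j+1}/r_j$.

**Lemma 5.** Suppose that $\|\mathcal D\varphi\|^2\ll_rT^{2r}A$ for all $r\geq0$ and all monomials $\mathcal D$ of degree $r$. Then for every $r$,
$$\int_{\mathcal X}|\varphi|^2(1+y/T)^{r}\ll_rA.$$

*Proof.* Consider the Siegel set of $g=uak$, with $u$ in a bounded fundamental domain for $U(\mathbb Z)\backslash U$ and $y_i=a_i/a_{i+1}\ge\sqrt3/2$. It covers $\mathcal X$ with bounded multiplicity, and $y(g)\asymp\max y_i$ on it.

Let $U_i$ be the abelian unipotent radical of the parabolic of type $(i,n-i)$. The function $z\mapsto\varphi(zg)$ has mean zero on the torus $U_i(\mathbb Z)\backslash U_i$. The restriction of $\mathrm{Ad}(g^{-1})$ to $\mathrm{Lie}(U_i)$ has norm $O(1/y_i)$. Parseval's identity on the torus therefore gives
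$$y_i^{2r}\int|\varphi(zg)|^2dz\ll_r\sum_{\deg\mathcal D=r}\int|\mathcal D\varphi(zg)|^2dz.$$
Integrate over the Siegel set and sum over $i$. ∎

Define the truncated cone
$$\Omega(J,R)=\{x\in\mathbb R^n:\ \|x\|\le R,\ \|(x_1,\dots,x_{n-1})\|\le\|x\|/J\}.$$

**Lemma 6.** If $J\gg H$ and $R^n\ll N/D_0$, then $\mathcal N_{\Omega(J,R)}\ll B(N)(1+y/T)^{n^2}$.

*Proof.* The cone lies in the convex body defined by $\|x\|\le R$ and $\|(x_1,\dots,x_{n-1})\|\le R/J$. Suppose the lattice points of this body span a subspace of dimension $k$. If $k\le1$, the count is at most $1$.

Let $k\ge2$. The section of the body by this subspace has volume $O(R^kH^{1-k})$. The sublattice in the subspace has covolume $\gg r_1\cdots r_k$. A convex body containing an affinely spanning set of lattice points contains $O(\text{volume}/\text{covolume})$ lattice points, by Blichfeldt's inequality. Hence
$$\mathcal N_{\Omega(J,R)}\ll\frac{R^kH^{1-k}}{r_1\cdots r_k}.$$

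We use Minkowski's theorem $r_1\cdots r_n\asymp1$ in two ways. First,
$$(r_1\cdots r_k)^{-n}\asymp\prod_{i\le k<j}\frac{r_j}{r_i}\le y^{nk(n-k)/2}.$$
Second, since $r_k\le R$,
$$(r_1\cdots r_k)^{-1}\asymp r_{k+1}\cdots r_n\le R^{n-k}y^{(n-k)(n-k+1)/2}.$$
Insert $y\le T(1+y/T)$. Up to the factor $(1+y/T)^{n^2}$, the first estimate bounds the count by $N^{k/n}H^{1-k}T^{-k(k-1)/2}$. Since $k\ge2$, the second bounds it by $N/(HT^{n-1})$. ∎

## 3. Test vectors

**Proposition 7.** There exist a closed set $S=US\subset P$ on which $|\det|\asymp D_0$, a function $F$ on $P$, bounded elements $Y_1,\dots,Y_{n-1}\in\mathfrak g$, and a linear form $\tau:\mathfrak g\to i\mathbb R$. They depend only on $T$ and $\nu$, and have the following properties.

For each $\pi\in\mathcal F(\nu,H)$ there is a smooth unit vector $v_\pi$ with $W_{v_\pi}|_P=F$. Writing $X'=\pi(X)-\tau(X)$, we have:

(i) $e_nY_k\in e_{n-k}+\mathrm{span}(e_{n-k+1},\dots,e_n)$;

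(ii) for every monomial $\mathcal D$ of degree $r\geq 0$, the function $W_{\mathcal Dv_\pi}|_P$ is supported in $S$, and $\|\mathcal Dv_\pi\|\ll_rT^r$;

(iii) $\|Y'_{k_1}\cdots Y'_{k_r}v_\pi\|\ll_rH^r$.

*Proof.* Put $\kappa=2\pi iT$. Let $\xi$ be the real companion matrix with eigenvalues $\nu_j/\kappa$. It has ones on the superdiagonal, a bounded last row, and zeros elsewhere. Set
$$\tau=\kappa\xi,\qquad\tau(X)=\sum\tau_{ij}X_{ij},\qquad Y_k=(\xi^{\mathsf T})^k.$$
Then (i) holds.

Let $E$ be the matrix with entries $\pi(E_{ij})$, and let $E'=E-\tau$. We need two classical facts [Mo, §§7.1–7.2], in which $\mu=\mu_\pi$.

- The characteristic identity $\chi(E)=0$ holds, where $\chi(t)=\prod_j(t-\mu_j-\frac{n-1}2)$.
- The operator $\operatorname{tr}E^k$ is the scalar $\sum\mu_j^k$ plus a fixed polynomial in $\mu$ of lower degree.

Let $\mathfrak p=\mathrm{Lie}(P)$. Call the entries $E'_{ij}$ *letters*, and call them *$\mathfrak p$-letters* if $i<n$. Put $\Lambda=\sqrt{HT}$, so that $\max(H,T^{1/2})\le\Lambda\le T$. Say that an operator has *size $A$* if it is a linear combination of words of bounded length, in which words of length $r$ have coefficients $O(A\Lambda^{-r})$. Sizes multiply under composition. A *$\mathfrak p$-operator* is one that uses only $\mathfrak p$-letters.

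Let $a=\mathrm{diag}(T^{n-1},\dots,T,1)$ and $\ell(v)=W_v(a)$. Then $\ell E_{ij}=\kappa\delta_{j,i+1}\ell$ for $i<j$.

*Step 1. We show that $\ell E'_{nj}=\ell Q_j$ for a $\mathfrak p$-operator $Q_j$ of size $\Lambda$.*

We claim that
$$\ell(E^k)_{1j}=\kappa^k\delta_{j,k+1}\ell\qquad(k+1\le j\le n).\tag{1}$$
This is clear for $k=0$. Assume it for $k$, and let $j\ge k+2$. Then
$$\ell(E^{k+1})_{1j}=\sum_{i\le k+1}\ell(E^k)_{1i}E_{ij},\qquad(E^k)_{1i}E_{ij}=E_{ij}(E^k)_{1i}+(E^k)_{1j}.$$
We have $\ell(E^k)_{1j}=0$. Also $\ell E_{ij}=0$ unless $i=k+1$ and $j=k+2$. This proves (1).

Let $\tilde E$ be $E$ with its last row replaced by the last row of $\tau$. By (1), $\ell(E^k)_{1n}$ vanishes for $k\le n-2$ and equals $\kappa^{n-1}\ell$ for $k=n-1$. Hence $\ell(E^k)_{1j}=\ell(\tilde E^k)_{1j}$ for $k<n$, and
$$\ell(E^n)_{1j}=\ell(\tilde E^n)_{1j}+\kappa^{n-1}\ell E'_{nj}.$$
The characteristic identity now gives $\ell E'_{nj}=\ell Q_j$ with $Q_j=-\kappa^{1-n}\chi(\tilde E)_{1j}$.

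Expand $\chi(\tilde E)$ in the entries of $\tilde E-\tau$, which are $\mathfrak p$-letters or zero. The constant term is $\chi(\tau)=O(HT^{n-1})$, because $\prod(\tau-\nu_j)=0$ and $\mu=\nu+O(H)$. Words of length $r\ge1$ have coefficients $O(T^{n-r})$. So $Q_j$ has size $\Lambda$.

*Step 2. We construct the vector.*

Let $\mathfrak b\subset\mathfrak p$ be the space of lower triangular matrices with last row zero. Put
$$\mathcal O=\{1+T^{-1/2}z:\ z\in\mathfrak b,\ \|z\|\le\tfrac12\},\qquad S=Ua\mathcal O.$$
Fix a nonzero smooth function $\phi$ on $\mathfrak b$ supported in $\|z\|<\frac12$. Define
$$F\big(ua(1+T^{-1/2}z)\big)=c\,\psi(u)\phi(z),$$
and let $F=0$ off $S$. Choose $c$ so that $F$ has norm one. By (F3) we obtain $v=v_\pi$.

Let $X\in\mathfrak p$ be bounded and $b\in\mathcal O$. Write $\mathrm{Ad}(b)X=X_1+X_2$, with $X_1\in\mathrm{Lie}(U)$ and $X_2\in\mathfrak b$. Since $\tau$ vanishes on $\mathfrak b$, the operator $X'$ acts on $f(b)=W_v(ab)$ by
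$$f\mapsto\tau(\mathrm{Ad}(b)X-X)f+\partial_{X_2b}f.$$
In the coordinate $z$, this is $T^{1/2}$ times a first order operator whose coefficients are bounded together with all their derivatives. Therefore
$$\|\omega v\|\ll_r\Lambda^r\tag{2}$$
for every word $\omega$ of length $r$ in $\mathfrak p$-letters.

*Step 3. We show that (2) holds for all words.*

For $p\in P$ and $X\in\mathfrak g$,
$$\pi(p)X'\pi(p)^{-1}=(\mathrm{Ad}(p)X)'+\tau(\mathrm{Ad}(p)X-X).$$
The last term is $O(T^{1/2})$ if $X$ is bounded and $p$ or $p^{-1}$ lies in $\mathcal O$.

For any smooth $v_0$, consider $W_{X'v_0}(ap)=\ell(\pi(p)X'v_0)$. Move $X'$ to the left of $\pi(p)$, apply Step 1, and move the result back. This gives
$$W_{X'v_0}(ap)=W_{Q(p)v_0}(ap),$$
where $Q(p)$ is a $\mathfrak p$-operator with words of length at most $n$. It has size $\Lambda$ uniformly for $p\in\mathcal O$.

Consequently, if $W_{v_0}|_P$ is supported in $S$, then so is $W_{X'v_0}|_P$, and
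$$\|X'v_0\|\ll\sum_\omega\Lambda^{1-\mathrm{length}(\omega)}\|\omega v_0\|.\tag{3}$$
Here $\omega$ runs over words of length at most $n$ in $\mathfrak p$-letters.

Now induct first on the number of letters from the last row, and then on the length. Move the leftmost last-row letter to the front of the word, using $[X',Y']=[X,Y]'+\tau([X,Y])$. The scalar here is $O(T)=O(\Lambda^2)$. The commutator terms are shorter and have no more last-row letters, so the induction hypothesis bounds them by $O(\Lambda^r)$. In the remaining term, (3) removes one last-row letter. This proves (2) for all words, and (ii) follows.

*Step 4. We prove (iii).*

The scalar $\operatorname{tr}E^{k+1}$ equals $\operatorname{tr}\tau^{k+1}+O(HT^k)$. In the expansion of $\operatorname{tr}(\tau+E')^{k+1}$, the linear term is
$$(k+1)\operatorname{tr}(\tau^kE')=(k+1)\kappa^kY_k'.$$
Hence $Y_k'$ equals a scalar $O(H)$ plus words of lengths $r\ge2$ with coefficients $O(T^{1-r})$. Since $T^{1-r}\le H\Lambda^{-r}$ for $r\geq 2$, the operator $Y_k'$ has size $H$. Now (2) gives (iii). ∎

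## 4. The upper bound

For $t\in\mathbb R^{n-1}$ put $Y_t=\sum t_kY_k$ and $g_t=\exp Y_t$. By (i), the map $t\mapsto[e_ng_t]\in\mathbb P^{n-1}(\mathbb R)$ is a diffeomorphism near $0$, with bounds depending only on $n$. By (F4), the measure on $ZU\backslash G$ in the coordinates $pg_t$ is then $\asymp|\det p|^{-1}dp\,dt$.

By (iii), unitarity and Taylor's theorem,
$$e^{-\tau(Y_t)}\pi(g_t)v_\pi=\sum_{j<r}\frac{(Y_t')^jv_\pi}{j!}+O_r\big((H\|t\|)^r\big),\tag{4}$$
where the error is measured in norm.

Let $J\ge C_0H$, where $C_0$ is a large constant. Let $\mathbb E_t$ denote the average over $\|t\|\le1/J$. By (4) with $r=1$, the number
$$\eta_\pi=\mathbb E_t\,e^{-\tau(Y_t)}\langle\pi(g_t)v_\pi,v_\pi\rangle$$
satisfies $|\eta_\pi-1|\le\frac12$. Put $W_\pi=\eta_\pi^{-1}W_{v_\pi}$ and $\varphi_\pi=\eta_\pi^{-1}\varphi_{v_\pi}$.

Since $F$, $g_t$ and $\tau$ do not depend on $\pi$, all complex numbers $c_\pi$ satisfy
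$$\sum_\pi c_\pi=\mathbb E_t\,e^{-\tau(Y_t)}\int_{U\backslash P}\Big(\sum_\pi c_\pi W_\pi(pg_t)\Big)\overline{F(p)}\,dp.$$
For $p\in S$ and $\|t\|\le1/J$, the vector $x(pg_t)$ lies in $\Omega_0=\Omega(J/C_1,\,C_1D_0^{-1/n})$, for a suitable constant $C_1$. The Cauchy–Schwarz inequality gives
$$\Big|\sum_\pi c_\pi\Big|^2\ll D_0J^{n-1}\int_{ZU\backslash G}\Big|\sum_\pi c_\pi W_\pi(g)\Big|^21_{\Omega_0}(x(g))\,dg.$$

Take $c_\pi=b_\pi\lambda_\pi(m)$, sum over $|m|\le N$, and apply Lemma 4. With $\varphi=\sum_{\pi\in\mathcal G}b_\pi\varphi_\pi$, we obtain
$$\sum_{|m|\le N}\Big|\sum_\pi b_\pi\lambda_\pi(m)\Big|^2\ll D_0J^{n-1}\int_{\mathcal X}|\varphi|^2\,\mathcal N_{N^{1/n}\Omega_0}.\tag{5}$$

Distinct $\pi$ are orthogonal. So by (ii) and (F2), Lemma 5 applies to $\varphi$ with $A=\sum|b_\pi|^2/w_\pi$. Take $J=C_0H$. Lemmas 5 and 6 bound the right side of (5) by $O\big(VB(N)\sum|b_\pi|^2/w_\pi\big)$.

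By duality, $\Delta(\mathcal G,N)$ is the least constant in the inequality
$$\sum_{|m|\le N}\Big|\sum_\pi b_\pi\lambda_\pi(m)\Big|^2\le\Delta(\mathcal G,N)\sum_\pi\frac{|b_\pi|^2}{w_\pi}.\tag{6}$$
This proves Theorem 2(a). ∎

## 5. The lower bound for long sums

Let $w=w(\mathcal G)\ge1$ and $N\ge(HT^2)^n$. We show that, for a constant $C$,
$$\Delta(\mathcal G,CN)\gg N^{-O(\varepsilon)}wB(N).\tag{7}$$
We may assume that $\varepsilon$ is small and $N$ is large. Put $\Theta=N^\varepsilon$. Use the construction of §4 with $J=H\Theta$ and $b_\pi=w_\pi$, and put $V'=D_0J^{n-1}$. Lemma 5 applies with $A=w$.

**Locating the mass of $\varphi$.** Inequality (5) with length $1$ gives $\int|\varphi|^2\mathcal N_{\Omega_0}\gg w^2/V'$. By Lemma 6, $\mathcal N_{\Omega_0}\ll(1+y/T)^{n^2}$. By Lemma 5, the region $y>T\Theta$ contributes $O_r(w\Theta^{-r})$ for every $r$, which is negligible. So the set
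$$\mathcal E=\{g\in\mathcal X:\ y(g)\le T\Theta,\ \mathcal N_{\Omega_0}(g)\ge1\}$$
satisfies
$$\int_{\mathcal E}|\varphi|^2\gg\Theta^{-n^2}w^2/V'.\tag{8}$$

**Counting vectors on $\mathcal E$.** Let $g\in\mathcal E$, and choose a primitive vector $x_1\in\mathcal L_g\cap\Omega_0$. Then $r_1\le\|x_1\|\ll T^{-(n-1)/2}$. We can extend $x_1$ to a basis with $\|x_j\|\ll\max(\|x_1\|,r_j)$ [Ca, Ch. V]. Since $y\le T\Theta$, this gives
$$\|x_j\|\ll\Theta^{j-1}T^{j-1}D_0^{-1/n}.$$

Put $R=(N/D_0)^{1/n}$, and consider the vectors $\sum k_jx_j$ with
$$\frac R{4\|x_1\|}\le k_1\le\frac R{2\|x_1\|},\qquad|k_j|\le\frac R{J\|x_j\|}\quad(j\ge2),\qquad\gcd(k_1,k_2)=1.$$
They are primitive and lie in $\Omega_1=\Omega(J/C_2,R)$, for a constant $C_2$.

The range of $k_1$ has length $\gg N^{1/n}$. For $j\geq2$, the range of $k_j$ has length $\gg N^{1/n}/(HT^{j-1}\Theta^{j})$. The first two ranges are long, because $HT\le N^{2/(3n)}$. So a positive proportion of the pairs $(k_1,k_2)$ are coprime. Letting only $k_1,\dots,k_k$ be nonzero, and choosing the best $k$, we get
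$$\mathcal N_{\Omega_1}(g)\gg\Theta^{-O(1)}\max_{2\le k\le n}\frac{N^{k/n}}{H^{k-1}T^{k(k-1)/2}}\gg\Theta^{-O(1)}B(N).$$
Together with (8), this gives
$$\int_{\mathcal X}|\varphi|^2\mathcal N_{\Omega_1}\gg\Theta^{-O(1)}B(N)\,w^2/V'.\tag{9}$$

**Bounding the same integral by $\Delta$.** The condition $|m|^{1/n}x(g)\in\Omega_1$ forces $g\in Zpg_t$, with $p\in P$, $\|t\|\ll1/J$ and $|m|\le2N|\det p|/D_0$. So Lemma 4 and (6) give
$$\int_{\mathcal X}|\varphi|^2\mathcal N_{\Omega_1}\ll\sum_\pi w_\pi\int_{\|t\|\ll1/J}\int_{U\backslash P}\frac{\Delta(\mathcal G,\,2N|\det p|/D_0)}{|\det p|}\,|W_\pi(pg_t)|^2\,dp\,dt.$$

For $p\in S$ the fraction is $O(\Delta(\mathcal G,CN)/D_0)$, and $\int|W_\pi(pg_t)|^2dp\ll1$.

For $p\notin S$ the fraction is $O(VN/D_0)$. Indeed $\Delta(\mathcal G,x)=0$ for $x<1$, and $\Delta(\mathcal G,x)\ll Vx$ for $x\geq1$ by Theorem 2(a). By (ii), the main terms in (4) vanish off $S$. So the integral of $|W_\pi(pg_t)|^2$ off $S$ is $O_r(\Theta^{-2r})$ for every $r$, and this part is negligible.

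Hence
$$\int_{\mathcal X}|\varphi|^2\mathcal N_{\Omega_1}\ll w\,\Delta(\mathcal G,CN)/V'.$$
Comparing with (9) proves (7). ∎

## 6. The lower bound from Dirichlet twists

In this section $m\in\mathbb N$, and $\lambda_\pi(m)$ means $\lambda_\pi(m,1,\dots,1)$. We have $\lambda_\pi(m)\ll m^{1/2+\varepsilon}$ by [JS].

**Proposition 8.** Let $Q\ge1$, $1\le M\le T/H$ and $\Theta=(QT)^\varepsilon$. If $N\ge\Theta^{4n}Q^nHMT^{n-1}$, then
$$\Delta_1(\mathcal G,N)\gg\Theta^{-1}Q^2M\,w(\mathcal G).$$

*Proof.* We may assume that $QT$ is large. "Negligible" means smaller than every fixed negative power of $QT$.

Let $\mathcal C$ be the set of even primitive Dirichlet characters of conductor $q\in(Q/10,Q]$, allowing $q=1$. Then $\#\mathcal C\asymp Q^2$. For $\chi\in\mathcal C$ with root number $\epsilon_\chi$, the function $L(s,\pi\times\chi)$ is entire and satisfies
$$L(s,\pi\times\chi)=\epsilon_\chi^nq^{n(1/2-s)}\gamma_\pi(s)L(1-s,\tilde\pi\times\bar\chi),\qquad\gamma_\pi(s)=\epsilon_\pi\prod_j\frac{\Gamma_{\mathbb R}(1-s+\bar\alpha_j)}{\Gamma_{\mathbb R}(s+\alpha_j)},$$
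where $|\epsilon_\pi|=1$.

The representation $\pi_\infty$ is induced from characters $\mathrm{sgn}^\iota|\cdot|^z$ and twisted discrete series of weights $k$. A character contributes $z$ to $\mu_\pi$ and $z+\iota$ to $\alpha$. A discrete series contributes $z\pm\frac{k-1}2$ to $\mu_\pi$ and $z+\frac{k\pm1}2$ to $\alpha$. So we can order $\alpha$ to have $\alpha_j=\nu_j+O(H)$. Let $\gamma$ be the function $\gamma_\pi$ with $\alpha$ replaced by $\nu$ and $\epsilon_\pi$ replaced by $1$.

Put
$$A=M\Theta,\qquad K=HA\Theta^2,\qquad t_0=K-\min_j\Im\nu_j,\qquad s_0=\tfrac12+it_0,\qquad N_0=Q^n\prod_j(t_0+\Im\nu_j).$$
Then $Q^2A\Theta\le N_0\le N/\Theta$.

Consider the rectangle in which $\Re s$ is bounded and $|\Im s-t_0|\le A\Theta$. There, all arguments of the gamma functions have modulus $\gg K$ and lie in narrow sectors around the imaginary axis. Stirling's formula gives
$$|q^{n(s-1/2)}\gamma(s)^{-1}|\asymp N_0^{\Re s-1/2},\qquad\frac d{ds}\log\frac{\gamma_\pi(s)}{\gamma(s)}\ll\frac HK .$$
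Both $\gamma_\pi$ and $\gamma$ have modulus one at $s_0$. So throughout the rectangle,
$$\gamma_\pi(s)/\gamma(s)=\theta_\pi\big(1+O(1/\Theta)\big),\qquad|\theta_\pi|=1.\tag{10}$$

Let $I(\sigma)$ be the vertical segment of the rectangle with real part $\sigma$, and let $\Phi(s)=\exp((s-s_0)^2/A^2)$. Define a sequence, independent of $\pi$, by
$$a_m=\sum_{\chi\in\mathcal C}\bar\epsilon_\chi^{\,n}\chi(m)\,\frac1{2\pi i}\int_{I(2)}\Phi(s)q^{n(s-1/2)}\gamma(s)^{-1}m^{-s}ds.$$
On the horizontal edges of the rectangle, $\Phi\ll e^{-\Theta^2}$. With the convexity bound, this shows that each shift of the segment below has a negligible cost.

Sum against $\lambda_\pi(m)$, shift to $I(-1)$, and apply the functional equation and (10). This gives
$$\sum_ma_m\lambda_\pi(m)=\theta_\pi\sum_{\chi\in\mathcal C}\frac1{2\pi i}\int_{(-1)}\Phi(s)L(1-s,\tilde\pi\times\bar\chi)\,ds+O(Q^2A/\Theta).$$
We have
$$\frac1{2\pi i}\int_{(-1)}\Phi(s)m^{s-1}ds=\frac A{2\sqrt\pi}\,m^{s_0-1}e^{-(A\log m)^2/4}.$$
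Since $A\ge\Theta$, the term $m=1$ dominates. Hence, for every $\pi\in\mathcal G$,
$$\Big|\sum_ma_m\lambda_\pi(m)\Big|\gg Q^2A.\tag{11}$$

Shifting far to the right shows that the terms $m>N_0\Theta$ contribute negligibly to (11). For $m\le N_0\Theta$, shift to $I(0)$. Up to a negligible error,
$$a_m=N_0^{-1/2}\sum_{\chi\in\mathcal C}\int_{|t-t_0|\le A\Theta}c(\chi,t)\chi(m)m^{-it}dt,\qquad c(\chi,t)\ll1.$$

Gallagher's hybrid large sieve [Ga] has constant $O(X+Q^2Y)$ for sums of length $X$, primitive characters of conductor at most $Q$, and $t$ in an interval of length $Y\geq1$. Its dual form gives
$$\sum_{m\le N_0\Theta}|a_m|^2\ll N_0^{-1}(N_0\Theta+Q^2A\Theta)\,Q^2A\Theta\ll Q^2A\Theta^2.$$
With (11), this gives $\Delta_1(\mathcal G,N)\gg w(\mathcal G)Q^2A\Theta^{-2}$, as required. ∎

## 7. Completion of the proof of Theorem 2

**Part (b).** Put $N'=N(TN)^{-4n\varepsilon}$. There are three cases for $\Delta_1$.

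- If $N'\le HT^{n-1}$, use $\Delta_1\ge w(\mathcal G)$.
- If $HT^{n-1}\le N'\le T^n$, use Proposition 8 with $Q=1$ and $M=N'/(HT^{n-1})$.
- If $N'\ge T^n$, use it with $Q=N'^{1/n}/T$ and $M=T/H$.

This proves the bound for $\Delta_1$. It also proves the bound for $\Delta$ when $N\ll(HT^2)^n$, since then $B\asymp B_1$. For larger $N$, apply (7) with $N/C$ in place of $N$.

**Part (c).** Li's bound [Li] gives $w_\pi\gg T^{-\varepsilon}$. So part (a) also bounds the unweighted norm, with an extra factor $T^\varepsilon$.

Part (a) with $N=1$ gives $w(\mathcal G)\ll V$. Hence at least half of the members of $\mathcal G$ have $w_\pi\ll1$. They form a subfamily with weights $T^{o(1)}$ and total weight $VT^{o(1)}$. Applying (b) to it proves (c), except for $\Delta_1$ when $n=3$ and $N\ge(HT^2)^3$.

In that range $VB(N)\asymp N$. Choose $\pi$ with $w_\pi\ll1$, and put $\Sigma(x)=\sum_{m\le x}|\lambda_\pi(m,1)|^2$. The function
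$$L(s,\pi\times\tilde\pi)=\sum_{m_1,m_2,d}|\lambda_\pi(m_1,m_2)|^2(m_1m_2^2d^3)^{-s}$$
has residue $\gg1$ at $s=1$ and analytic conductor $O(T^9)$. Shifting a smoothed sum of its coefficients to $\Re s=-\varepsilon$ leaves an error $O(T^{9/2+O(\varepsilon)})$. Since $N\ge T^6$, the sum of the coefficients up to $N$ is $\gg N$.

The Hecke relation
$$\lambda_\pi(m_1,m_2)=\sum_{e\mid(m_1,m_2)}\mu(e)\lambda_\pi(m_1/e,1)\overline{\lambda_\pi(m_2/e,1)}$$
then gives
$$N\ll N^\varepsilon\sum_{m,d}|\lambda_\pi(m,1)|^2\,\Sigma\big(N/(m^2d^3)\big).$$
By [Li], $\Sigma(x)\ll x(xT)^\varepsilon$. So $\Sigma(x)\ll\Sigma(N)^{1/3}x^{2/3}N^\varepsilon$ for $x\le N$. Inserting this gives $\Sigma(N)\gg N^{1-O(\varepsilon)}$. Finally, $\Delta_1(\mathcal G,N)\ge w_\pi\Sigma(N)$. ∎

## 8. Proof of Theorem 3

In this section $W_\pi$ and $\varphi_\pi$ come from an $SO(n)$-fixed unit vector. Implied constants may also depend on $\sigma$ and on a small parameter $0<\delta<\sigma$.

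**An upper bound for Whittaker functions.** Let $W=\sum b_\pi W_\pi$, with $\pi\in\mathcal M(T)$, and put $D_1=D_0/T^{n-1}$. The elliptic Laplacian of $G$ acts on these vectors by a scalar $O(T^2)$, so the hypothesis of Lemma 5 holds. Apply Lemmas 4–6 to the ball $\Omega(1,x^{-1/n})$, with $H=1$, and keep only $m=(1,\dots,1)$. For $x>0$ this gives
$$\int_{D(g)\ge x}|W(g)|^2dg\ll\Big(1+\frac{D_1}x\Big)\sum_\pi\frac{|b_\pi|^2}{w_\pi}.\tag{12}$$

**Reduction to small families.** For a Maass form, $\pi_\infty$ is a spherical principal series twisted by $\mathrm{sgn}^\iota$, with $\iota\in\{0,1\}$. We have $\{\mu_j\}=\{-\bar\mu_j\}$, and $|\Re\mu_j|\le\frac12-\frac1{n^2+1}$ by [LRS]. If $\sigma_\pi>0$, then two of the $\mu_j$ have the same imaginary part.

So the forms to be counted split into $O(T^{n-2})$ families $\mathcal G$ of the following kind. The sign $\iota$ is fixed, and every parameter $\mu$ lies within $\delta$ of the parameter $\rho$ of one member $\pi_0$. Put $\sigma_0=\sigma_{\pi_0}\ge\sigma$, and order $\rho$ so that $\Re\rho_1=-\sigma_0$. Since two imaginary parts agree,
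$$\beta:=\prod_{i<j}(1+|\rho_i-\rho_j|)\ll D_0/T.$$

**Stade's formula.** By [St], up to a constant of modulus one,
$$\Psi_\pi(s):=\int_{ZU\backslash G}W_\pi\overline{W_{\pi_0}}D^sdg=\frac{c}{\Gamma_{\mathbb R}(ns)}\prod_{i,j}\frac{\Gamma_{\mathbb R}(s+\mu_i+\bar\rho_j)}{|\Gamma_{\mathbb R}(1+\mu_i+\bar\mu_j)\Gamma_{\mathbb R}(1+\rho_i+\bar\rho_j)|^{1/2}},$$
where $c>0$ depends only on $n$. The integral converges for $\Re s\ge1$. For $\pi=\pi_0$ it converges for $\Re s>2\sigma_0$, by positivity and Landau's theorem.

Put
$$P_\pi(s)=\prod_{(i,j)\ne(1,1)}\frac{s+\mu_i+\bar\rho_j}{1+|\rho_i-\rho_j|},\qquad s_\pi=-\mu_1-\bar\rho_1.$$
This polynomial has bounded coefficients, and $|s_\pi-2\sigma_0|\le\delta$. In the strip $-\frac12\le\Re s\le2$, the only pole of $P_\pi\Psi_\pi$ is a simple pole at $s_\pi$. Pair the factors $(i,j)$ and $(j,i)$ and apply Stirling's formula. In this strip we obtain
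$$(s-s_\pi)P_\pi(s)\Psi_\pi(s)\ll\beta^{\Re s-1}(1+|s|)^{O(1)},$$
and also
$$\Big|\operatorname*{res}_{s=s_\pi}P_\pi\Psi_\pi\Big|\asymp\beta^{\Re s_\pi-1},\qquad\Psi_{\pi_0}(2\sigma_0+\delta)\ll\beta^{2\sigma_0+\delta-1}.$$

Fix a nonzero smooth $h\ge0$ supported in $[1,2]$, and put $h_k=(u\,\partial_u)^kh$. Let $x\le c_0\beta$, where $c_0$ is a small constant. Mellin inversion and a shift to $\Re s=-\frac12$ give
$$\Big|\int W_\pi\overline{W_{\pi_0}}\ \big(P_\pi(u\partial_u)h\big)(D/x)\,dg\Big|\gg\beta^{-1}(\beta/x)^{2\sigma_0-\delta},$$
because the residue dominates the shifted integral, which is $O(\beta^{-1}(x/\beta)^{1/2})$.

So the same lower bound holds with some $h_k$, $k<n^2$, in place of $P_\pi(u\partial_u)h$. After splitting $\mathcal G$ into $n^2$ parts, we may assume that $k$ does not depend on $\pi$. Choose phases $\theta_\pi$ that make these integrals positive. Put $W=\sum_{\pi\in\mathcal G} w_\pi\theta_\pi W_\pi$ and $w=w(\mathcal G)$.

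By the Cauchy–Schwarz inequality and (12),
$$w^2\beta^{-2}(\beta/x)^{4\sigma_0-2\delta}\ll\int_{D\ge x}|W|^2\int_{D\ge x}|W_{\pi_0}|^2\ll w\Big(1+\frac{D_1}x\Big)\beta^{-1}(\beta/x)^{2\sigma_0+\delta}.$$
Take $x=c_0\min(\beta,D_1)$. If $\beta\ge D_1$, we get $w\ll T^{O(\delta)}\beta^{1-2\sigma}D_1^{2\sigma}$. Otherwise we get $w\ll D_1$. In both cases
$$w\ll D_0\,T^{-1-2(n-2)\sigma+O(\delta)}.$$

Sum over the $O(T^{n-2})$ families, and use $D_0T^{n-1}=T^{d_n}$ and $w_\pi\gg T^{-\varepsilon}$. Taking $\delta$ small proves Theorem 3. ∎
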